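# New Online Algorithms for Metrical Task Systems in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study randomized algorithms for metrical task systems whose $n$ states are points of a normed space. In Euclidean space we obtain a competitive ratio of $\tilde O(\log^{3/2} n)$, regardless of the dimension and the aspect ratio, and the same bound follows for all weighted trees. In $\ell_p$, $1<p<\infty$, the ratio is $\tilde O(\log^{2-1/\max\{p,2\}} n)$, and we prove this optimal up to $\mathrm{poly}(\log\log n)$ factors. The best published bound in these settings was the $O(\log^2 n)$ that holds for all metrics [BCLL19]. More generally, we determine the exponent for every infinite-dimensional Banach space: it is $2-1/q$, where $q$ is the infimal martingale cotype.

The algorithm adapts the data-dependent tree weights that Chen, Jayaram, Levi and Waingarten [CJLW22] introduced for streaming. The cells of our tree are tubes in space-time. An edge is weighted by how far the offline trajectory strays from the axis of its tube, and the branching of the tree is charged to the average growth of balls along that trajectory.

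## 1 Introduction

We study metrical task systems (MTS), a basic model of online decision making due to Borodin, Linial and Saks [BLS92]. Let $(X,d)$ be an $n$-point metric space with a starting state $z_0$. At each step $t$, the algorithm sees a task $c_t:X\to\mathbb R_{\ge0}$ and then picks a state $z_t\in X$. Its cost is
$$\sum_t \big(d(z_{t-1},z_t)+c_t(z_t)\big).$$
A randomized algorithm is $C$-competitive if, on every fixed task sequence, its expected cost is at most $C$ times the offline optimum plus a constant independent of the sequence. The model covers, for example, power management and prediction with switching costs.

In many applications a state is a vector of parameters, and changing it costs the norm of the change. We therefore take $X$ to be a subset of a normed space $\mathcal X$. We write $\mathsf{MTS}_{\mathcal X}(n)$ for the supremum of the optimal randomized ratio over subsets of at most $n$ points.

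**Prior Work on Randomized MTS.** The deterministic ratio is $2n-1$ in every metric, and the randomized ratio of the uniform metric is $\Theta(\log n)$ [BLS92]. Polylogarithmic ratios for all metrics were obtained through random embeddings into hierarchically separated trees [BBBT97, FM03]. Bubeck, Cohen, Lee and Lee [BCLL19] achieved $O(\log n)$ on such trees, which gives $O(\log^2 n)$ in general by [FRT04]. They also obtained $O(D\log n)$ on trees of depth $D$. Other $O(\log^2 n)$ algorithms appear in [CL19, EL22].

Bubeck, Coester and Rabani [BCR23] proved that every metric requires $\Omega(\log n)$, and that certain diamond-like graphs require $\Omega(\log^2 n)$. This settles the worst case but leaves open which geometries admit a better ratio. Fiat and Mendel [FM03, Section 6] had already asked how to get below $\log^2 n$, noting that black-box tree embeddings seem unable to do so. To our knowledge, no published bound for Euclidean spaces, or for general weighted trees, is $o(\log^2 n)$.

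### 1.1 Our Results

The answer is governed by a classical invariant. A *dyadic martingale* is a finite sequence $M_i=M_{i-1}+\xi_i a_i$ in $\mathcal X$, where $M_0$ is fixed, the $\xi_i$ are independent uniform signs, and $a_i$ depends only on the earlier signs. For $q\ge2$, we say that $\mathcal X$ has *martingale cotype $q$ with constant $K$* if
$$\mathbb E\sum_i\|a_i\|^q\le K\quad\text{for every dyadic martingale that stays in the unit ball.}$$
This is the bounded form of Pisier's notion [Pis75], and is implied by it. Throughout, $\tilde O$ hides powers of $\log\log n$.

**Theorem 1 (MTS Algorithm).** *If $\mathcal X$ has martingale cotype $q$ with constant $K$, then*
$$\mathsf{MTS}_{\mathcal X}(n)=O_{q,K}\big((\log n)^{2-1/q}(\log\log n)^{3-1/q}\big).$$

For $1<p<\infty$ and $q=\max\{p,2\}$, the space $\ell_p$ satisfies $\|x\|^q+\kappa_p\|a\|^q\le\frac12(\|x+a\|^q+\|x-a\|^q)$ for some $\kappa_p>0$ [BCL94]. Summing along a martingale gives cotype $q$. Moreover, any $n$ points of a weighted tree embed into $\ell_2$ with distortion $O(\sqrt{\log\log n})$ [Mat99]. This yields the following.

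**Corollary 2 ($\ell_p$ Spaces and Trees).** *For fixed $1<p<\infty$, every $n$-point subset of $\ell_p$ admits an $\tilde O(\log^{2-1/\max\{p,2\}}n)$-competitive algorithm. Every $n$-point tree metric admits an $O(\log^{3/2}n\,(\log\log n)^3)$-competitive algorithm.*

These results concern the competitive ratio only. The algorithm is not efficient.

**Lower Bounds.** The exponents for $\ell_p$ cannot be improved, and the same holds in every infinite-dimensional Banach space.

**Theorem 3.** *For fixed $1<p<\infty$, we have $\mathsf{MTS}_{\ell_p}(n)=\Omega\big((\log n/\log\log n)^{2-1/\max\{p,2\}}\big)$.*

**Theorem 4 (The Exponent of a Banach Space).** *Let $\mathcal X$ be an infinite-dimensional Banach space, and let $q(\mathcal X)\in[2,\infty]$ be the infimum of its martingale cotypes. Then*
$$\limsup_{n\to\infty}\frac{\log \mathsf{MTS}_{\mathcal X}(n)}{\log\log n}=2-\frac1{q(\mathcal X)}.$$
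*In particular, the exponent is below $2$ if and only if $\mathcal X$ is superreflexive.*

The lower bounds use the race and the escape price of [BCR23], which we realize along an arbitrary martingale. Christianson [Chr26] recently adapted the same construction to convex body chasing.

### 1.2 Technical Overview

#### 1.2.1 The Main Idea: Edge Weights that Depend on the Trajectory

The standard algorithm has two steps, each of which loses a factor of $\log n$:

1. Replace $X$ by a tree of nested cells, weighting each edge by the diameter of its cell.
2. Run a multiplicative-weights rule at every node of the tree.

Chen et al. [CJLW22] removed a similar extra logarithm from the Quadtree approximation of the Earth Mover's Distance (EMD). They weight an edge by the average distance between the data points in its cells. They then show that a large average forces a ball to grow quickly, which can happen at only a few scales. We use both parts of this idea, although none of their lemmas.

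Our data is the offline trajectory. We enclose each piece of it in a *tube* around a point moving at constant velocity, and use the radius of the tube as the edge weight. The radius can be far smaller than the distance the tube covers, so these weights do not dominate the metric.

#### 1.2.2 Implementing Step 1: A Tree of Tubes

Suppose a piece of duration $\sigma$ strays a distance $S$ from its chord. Martingale cotype bounds the sum of $(S/\sigma)^q\sigma$ over all pieces by the cost of the trajectory, in the spirit of Jones's flatness estimate [Jon90]. Over $\tilde O(\log n)$ scales, Hölder's inequality then reduces the loss in Step 1 to $\tilde O(\log^{1-1/q}n)$.

The trajectory is unknown, so the tree must contain the tubes of all trajectories. Points therefore have many copies, as in [BM04, EL22]. This raises two difficulties. In high dimensions, naming one axis may take $\log n$ bits at every scale, and Step 2 pays for the total number of bits. The number of scales is also unbounded.

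Averaging resolves both. An axis is determined by two points, which we may choose at *typical* times of the piece. Naming them costs the average logarithmic growth of balls along the piece, and these averages telescope to $\tilde O(\log n)$. Scales with almost no growth are merged for free.

#### 1.2.3 Implementing Step 2: From Tubes to an Online Algorithm

Each tube has a clock that accounts for the cost incurred inside it. A node mixes its children by shifted exponential weights, as in [BCLL19, CL19], and gives no mass to a child whose clock is far ahead. At any moment, the mass in a tube thus lies near a single cross-section, and rearranging it costs only the radius.

## 2 Preliminaries

Until Section 5, $\mathcal X$ has martingale cotype $q$ with constant $K$, and constants may depend on $q$ and $K$. Scale $X$ to have minimum distance $1$, and let $\Delta$ be its diameter. We may assume that $n$ exceeds a large constant. For a small constant $c_0>0$, set
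$$\lambda=\lceil\log_2 n\rceil,\quad \Lambda=\lambda\ln\lambda,\quad \delta=\lambda^{-2},\quad \varepsilon=\frac{c_0}{\Lambda^{1-1/q}},\quad \eta=\frac{c_0}{\Lambda\ln\lambda},\quad Z=\lceil\Delta/\delta\rceil .$$

Allowing infinite task values does not change the problem. We can cap $c_t$ at $\min c_t+2\Delta$, since an algorithm in a capped state can visit the cheapest state and return.

**Fractional algorithms.** Present $c_t$ throughout the time interval $(t-1,t]$. A fractional algorithm maintains a distribution $\mu$ on $X$. It pays $\int\langle c,\mu\rangle$ plus the length of the path of $\mu$ in EMD. This yields a randomized algorithm of no greater expected cost: simulate each interval, select a moment at which $\langle c_t,\mu\rangle$ is at most its average, and couple consecutive selected distributions optimally.

**Leaders.** Let $B(x,\rho)$ denote the closed ball in $X$. Given distinct priorities $U(z)$, the *leader* of a ball is its point with the smallest $U$, and $\omega(x,\rho)$ is the priority of the leader of $B(x,\rho)$. One should think of $1/\omega(x,\rho)$ as the size of the ball, as in Cohen's least-element lists [Coh97].

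**Lemma 2.1.** *There are distinct priorities $U:X\to[n^{-2},1]$ such that, for every $x\in X$:*

*(a) the balls $B(x,\rho)$, $\rho\ge0$, have $O(\lambda)$ different leaders;*

*(b) for every $k\ge1$, the set $\mathcal L(x,k)=\{z: U(z)\le k\,\omega(x,\|z-x\|)\}$ has size $O(k\lambda^2)$.*

*Proof.* Draw the priorities independently and uniformly from $[0,1]$. All are at least $n^{-2}$ with probability at least $1-1/n$. List the points as $z_1,\dots,z_n$ by distance from $x$.

Every leader is a prefix minimum of this list. The events that $z_j$ is a prefix minimum are independent with probabilities $1/j$. A Chernoff bound gives (a) for all $x$ with high probability.

With probability at least $1-n^{-2}$, we have $\min_{i\le j}U(z_i)\le4\lambda/j$ for all $x$ and $j$. In that case $z_j\in\mathcal L(x,k)$ implies $U(z_j)\le4k\lambda/j$. The latter events are independent, with total probability $O(k\lambda^2)$. A Chernoff bound, and a union bound over $x$ and the powers of two $k\le 2n$, give (b). ∎

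**Lemma 2.2.** *There is a convex function $\varphi$ from the unit ball to $[0,K]$, with $\varphi(0)=0$, such that for all $\beta\in[0,1]$,*
$$\beta\varphi(v_1)+(1-\beta)\varphi(v_2)-\varphi(\beta v_1+(1-\beta)v_2)\ \ge\ 2\min\{\beta,1-\beta\}\,\big\|\tfrac{v_1-v_2}2\big\|^q .$$

*Proof.* Let $\psi(v)\in[0,K]$ be the supremum of $\mathbb E\sum\|a_i\|^q$ over dyadic martingales in the unit ball that start at $v$. Put $\varphi=\psi(0)-\psi$. Joining two martingales by a first step proves the inequality for $\beta=1/2$. Thus $\varphi$ is bounded and midpoint convex, hence convex. It is even, hence nonnegative. The left side is concave in $\beta$ and vanishes at $0$ and $1$, which gives the general case. ∎

**Definition 2.3 (Tube Trees).** A *tube* consists of a duration $D>0$, a radius $R\ge0$, and an affine axis $\gamma:[0,1]\to\mathcal X$ with $\|\gamma(1)-\gamma(0)\|\le4D$.

A *tube tree* is a finite rooted tree with a tube $(\gamma_u,D_u,R_u)$ at each node $u$. A leaf has duration $1$, radius $0$, and a constant axis equal to a point of $X$. Each edge $e=(u,v)$, with $u$ the parent, has a window $W_e=[a_e,a_e+w_e]\subseteq[0,D_u]$, a weight $0<r_e\le R_u$, and an integer code length $b_e\ge100$. We require:

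- **(T1)** $D_v\le(1-\eta b_e)w_e-\varepsilon r_e$.
- **(T2)** $\|\gamma_u((a_e+sw_e)/D_u)-\gamma_v(s)\|+R_v\le0.99\,r_e$ for all $s\in[0,1]$. Also, $r_e=R_u$ unless $\gamma_u$ is constant.
- **(T3)** For all $u$, $\theta$ and $b$, at most $2^b$ edges $e$ leaving $u$ have $b_e=b$ and $\theta\in W_e$.

A leaf *spells* the one-letter word consisting of its point. An internal node spells every concatenation of words spelled by some of its children, provided their windows appear from left to right with disjoint interiors.

## 3 Analysis of Tube Trees for MTS

Call a word $z_1\cdots z_m$ over $X$ *admissible* if $m\ge Z$ and $m+\sum_j\|z_{j+1}-z_j\|\le3Z$. The following is our main lemma. We derive Theorem 1 from it here and prove it in Section 4.

**Lemma 3.1 (Tube Tree Lemma).** *There is a tube tree whose root has duration and radius $O(Z)$ and spells every admissible word.*

### 3.1 The Algorithm

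The algorithm runs in phases, each on a fresh copy of this tree. Every node $u$ has a clock $x_u$ and a distribution $\mu_u$, and we play the distribution of the root. A leaf starts with clock $0$, and its distribution is the unit mass at its point.

For an edge $e=(u,v)$, define
$$\kappa_e=\frac{w_e-\varepsilon r_e}{D_v},\qquad \theta_e=a_e+\kappa_ex_v,\qquad f_e(l)=\frac{\big(\exp(b_el/(\varepsilon r_e))-1\big)_+}{\exp(b_e)-1}.$$
By (T1), $0<1/\kappa_e\le1-\eta b_e$. At an internal node $u$, let $\theta_u$ be the unique solution of $\sum_ef_e(\theta_u-\theta_e)=1$, where sums run over the edges $e=(u,v)$ leaving $u$. Set
$$l_e=(\theta_u-\theta_e)_+,\qquad \pi_e=f_e(l_e),\qquad \mu_u=\sum_e\pi_e\mu_v,\qquad x_u=\theta_u-\sum_e\int_0^{l_e}f_e .$$
Since $f_e(\varepsilon r_e)=1$, we have
$$l_e\le\varepsilon r_e,\qquad 0\le\theta_u-x_u\le\sum_e\pi_el_e\le\varepsilon R_u. \tag{1}$$
In particular $x_u\ge\sum_e\pi_e\theta_e\ge0$, and
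$$x_v<D_v\quad\Longrightarrow\quad x_u\le\theta_u<a_e+w_e\le D_u. \tag{2}$$

An edge is *open* once $\theta_u\ge a_e$, and *active* if $\pi_e>0$. Active edges are open. The clock of a leaf at $z$ advances at rate $c(z)$ when all edges above it are open, and otherwise stands still.

A node $v$ is *spent* if $x_v\ge D_v$. By (2), no node is spent initially. When $x_u\le D_u$, write $p_u=\gamma_u(x_u/D_u)$.

Whenever there are spent nodes, we pause the input and take a spent node $v$ with no spent proper ancestor. If $v$ is the root, the phase ends. Otherwise, let $e=(u,v)$ be the edge above it, and *retire* $v$ as follows.

1. Remove the proper descendants of $v$, keeping the current $x_v$ and $\mu_v$.
2. Raise $x_v$ at unit rate, while translating $\mu_v$ rigidly along with $p_u$.
3. If a proper ancestor of $v$ becomes spent, stop and handle the highest such ancestor in the same way. Otherwise, stop as soon as $\pi_e=0$ and delete $v$.

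Step 2 stops, because $x_u\ge\theta_e-\varepsilon R_u$ while $e$ is active. The tree is finite, so every pause ends. Only the node being retired can have a clock exceeding its duration. Distributions may leave $X$ during a pause, but they are supported on $X$ whenever the input runs.

Dots denote derivatives in a time parameter that also runs during pauses. The number $\theta_u$ is a monotone Lipschitz function of the $\theta_e$. So all clocks and all $\theta_u$ are nondecreasing and Lipschitz, and almost everywhere
$$\dot x_u=\sum_e\pi_e\dot\theta_e . \tag{3}$$

### 3.2 The Cost of a Phase

We first show that the edge weights bound the distances that the algorithm actually encounters.

**Lemma 3.2.** *If $e=(u,v)$ is active, then $\mu_v$ is supported within distance $r_e$ of $p_u$. Hence $\mu_u$ is supported within $R_u$ of $p_u$ for every node $u$ that is not being retired.*

*Proof.* We induct from the leaves. Suppose $v$ is not being retired, and put $s=x_v/D_v$. Then $\theta_e$ is within $\varepsilon r_e$ of $a_e+sw_e$. By (1), it is also within $\varepsilon R_u$ of $x_u$.

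The distance from $p_u$ to $\gamma_u((a_e+sw_e)/D_u)$ is therefore zero if $\gamma_u$ is constant, and at most $8\varepsilon R_u\le0.01r_e$ otherwise. Now apply (T2) and the inductive hypothesis. If $v$ is being retired, the claim held when its retirement began, and the translation preserves it. ∎

**Lemma 3.3.** *The algorithm pays $O(Z/(\varepsilon\eta))$ in each phase.*

*Proof.* Active edges are open and $\kappa_e\ge1$. By (3) and induction, the root clock advances at least as fast as service cost accrues. The service cost is thus $O(Z)$.

For the movement, set $\dot M_v=0$ for leaves and for a node being retired. For other nodes, set
$$\dot M_u=\sum_e\pi_e\dot M_v+\sum_er_e|\dot\pi_e|+4\dot x_u .$$
This bounds the speed of $\mu_u$ in EMD. Indeed, by Lemma 3.2, mass passing between children can be routed through $p_u$ at the cost given by the second term. The last term pays for translating a retiring child.

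Let $C=300/(\varepsilon\eta)$. We construct potentials $P_u\in[0,200R_u]$ satisfying
$$\dot M_u\le C\dot x_u+\dot P_u. \tag{4}$$
Leaves have $P_u=0$, and a potential is frozen when the retirement of its node begins. Consider any other node $u$, and assume (4) for its children.

Put $\varrho_e=1/(\exp(b_e)-1)$. Every active edge, except possibly one leading to a retiring child, has $\theta_u\in W_e$. By (T3),
$$\sum_{e\text{ active}}b_e\varrho_e\le\sum_{b\ge100}\frac{b(2^b+1)}{\exp(b)-1}\le\alpha:=10^{-3}.$$
Inactive edges have $\dot\pi_e=\dot l_e=0$ almost everywhere. For an active edge,
$$r_e\dot\pi_e=\frac{b_e}{\varepsilon}(\pi_e+\varrho_e)(\dot\theta_u-\dot\theta_e),\qquad\text{so}\qquad r_e(\dot\pi_e)_-\le\frac{b_e}\varepsilon(\pi_e+\varrho_e)\dot\theta_e ,$$
where $(t)_-=\max\{-t,0\}$. In the terms with $\varrho_e$, substitute $\dot\theta_e=\dot\theta_u-\dot l_e$. Using (3), we obtain
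$$\sum_er_e(\dot\pi_e)_-\le\frac1\varepsilon\sum_e(b_e+\alpha)\pi_e\dot\theta_e+\dot Q_u, \tag{5}$$
where
$$Q_u=\alpha R_u+\frac1\varepsilon\Big(\alpha(\theta_u-x_u)-\sum_eb_e\varrho_el_e\Big).$$
By (1), $Q_u\in[0,2\alpha R_u]$.

Define $P_u=\sum_e\pi_e(r_e+P_v)+200Q_u$. By (T2), $0\le P_v\le198r_e$, so $0\le P_u\le200R_u$. The same bounds give
$$\pi_e\dot P_v+r_e|\dot\pi_e|\le\frac{d}{dt}\big(\pi_e(r_e+P_v)\big)+200\,r_e(\dot\pi_e)_- .$$
Combine this with (3), (5) and $\dot x_v\le(1-\eta b_e)\dot\theta_e$:
$$\dot M_u\le\sum_e\pi_e\dot\theta_e\Big(C(1-\eta b_e)+\frac{200(b_e+\alpha)}\varepsilon+4\Big)+\dot P_u\le C\dot x_u+\dot P_u .$$
This proves (4). Integrating it at the root bounds the movement by $O(CZ)$. Moving to the initial distribution of the phase adds $O(Z)$, by Lemma 3.2 and $\Delta\le Z$. ∎

**Lemma 3.4.** *Every offline solution pays at least $Z$ in each completed phase.*

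*Proof.* Consider leaves $v_1,\dots,v_m$ through which the root spells a word. While $v_j$ is unspent, (2) shows that none of its ancestors is spent. So $v_j$ is not removed, and the phase does not end.

Let $e$ and $e'$ be the edges toward $v_j$ and $v_{j+1}$ at their lowest common ancestor $u$. While $v_j$ is unspent, (2) gives $\theta_u<a_e+w_e\le a_{e'}$, so $e'$ is not open. Thus, in a completed phase, the leaves $v_1,\dots,v_m$ each collect a unit of cost, one after another.

Suppose an offline solution pays less than $Z$ inside the phase $[t_0,t_k]$. Say it occupies $y_i$ during $(t_{i-1},t_i)$ and pays service cost $s_i$ there, with consecutive states distinct. Each move costs at least $1$, so $k\le Z$.

Form a word whose $i$-th block has $\lfloor s_i\rfloor+1$ copies of $y_i$, and append $Z$ more copies of $y_k$. This word is admissible. By induction, block $i$ finishes strictly after $t_i$, because it starts no earlier than $t_{i-1}$ and needs more than $s_i$ cost at $y_i$. For $i=k$, this contradicts the phase ending at $t_k$. ∎

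**Proof of Theorem 1 assuming Lemma 3.1.** By Lemmas 3.3 and 3.4, the competitive ratio is $O(1/(\varepsilon\eta))=O(\Lambda^{2-1/q}\ln\lambda)$. The last phase contributes only an additive constant. ∎

## 4 Proof of Lemma 3.1

We first build a tree for one admissible word and bound its duration. We then combine the trees of all admissible words and verify (T3).

### 4.1 Decomposing a Word

Replace each letter by a *real atom* of duration $1$, located at that letter. Between consecutive distinct letters $z,z'$, insert *dummy atoms* of durations $2,4,\dots,2^k$ at $z$ and then $2^{k-1},\dots,2$ at $z'$. Here $k\ge1$ is least with $2^k\ge\|z-z'\|$.

Adjacent durations differ by a factor of at most $2$. Each atom's duration is at least its distance to the next atom. The total duration $N$ satisfies $Z\le N\le18Z$.

Atoms are the initial *pieces*. Repeatedly merge the two adjacent pieces $I_1,I_2$ of least total duration into a piece $I$, until a single piece $F$ remains. The *scale* of $I$ is $\sigma_I=D_{I_1}+D_{I_2}$, and an atom has $\sigma_I=D_I$. The duration $D_I$ is defined in (10) below and lies in $[\sigma_I,2\sigma_I]$. Until then, we use this bound only for pieces created before $I$.

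**Claim 4.1.** *If $J$ is a child of $I$, then $\sigma_I/11\le D_J\le\sigma_I/1.1$ and $\sigma_I/22\le\sigma_J\le\sigma_I/1.1$.*

*Proof.* It suffices to show that $D_H\le10D_O$ for any adjacent pieces $O,H$. By symmetry, let $O$ be on the left. If $H$ is an atom, then $D_H\le2D_O$.

Otherwise $H=PQ$. When $P$ and $Q$ were merged, their left neighbor was contained in $O$, so minimality gives $D_Q\le D_O$. If $P$ is an atom, then $D_P\le2D_O$. If $P=P'Q'$, minimality at that merge gives $D_{Q'}\le D_O$ and $D_{P'}\le D_Q$, so $D_P\le4D_O$. In both cases $D_H\le2(D_P+D_Q)\le10D_O$. ∎

**Curves and chords.** Each piece has a step function $y_I:[0,1]\to X$. For an atom, it is the atom's location. For a merged piece, it traverses $y_{I_1}$ on $[0,\beta_I)$ and then $y_{I_2}$, where $\beta_I=D_{I_1}/\sigma_I$.

The *chord* $\chi_I:[0,1]\to\mathcal X$ is the affine map from the first atom of $I$ to the atom following $I$, or to the last atom if none follows. All values of $y_I$ and $\chi_I$ are within $\sigma_I$ of each other.

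For an atom, put $S_I=h_I=\|\chi_I(1)-\chi_I(0)\|$. Otherwise put
$$h_I=\|\chi_{I_2}(0)-\chi_I(\beta_I)\|,\qquad S_I=h_I+1.02\max\{S_{I_1},S_{I_2}\}.$$
Let $Y_I=S_I+\delta\sigma_I$. Induction and Claim 4.1 give
$$\|y_I-\chi_I\|_\infty\le S_I\le14\sigma_I,\qquad Y_J\le Y_I/1.02\ \text{ for each child }J. \tag{6}$$

**Growth.** For a merged piece, define
$$G_I(s)=\ln\frac{\omega(y_I(s),\delta\sigma_I/2)}{\omega(y_I(s),200\sigma_I)},\qquad \bar G_I=\int_0^1G_I(s)\,ds\in[0,2\lambda].$$
For an atom, set $\bar G_I=\lambda$.

A time $s$ of a merged piece is *typical* if $G_I(s)\le100\bar G_I$. Atypical times have measure less than $0.01$. The time $s$ is *settled* if the leader of $B(y_I(s),2\sigma_I)$ is within $\delta\sigma_I$ of $y_I(s)$. A merged piece is *quiet* if its unsettled times have measure at most $0.01$. All other pieces, including atoms, are *loud*.

**Claim 4.2.** *In a quiet piece $I$, the leader of $B(y_I(s),2\sigma_I)$ is the same point $o_I$ for all settled $s$. If $I$ and its child $J$ are both quiet, then $o_J=o_I$.*

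*Proof.* For two settled times, each leader lies in the other's ball, so the leaders agree.

The child $J$ occupies at least $1/11$ of the time of $I$, so some moment is settled in both. Let $y$ be the position at that moment. Then $\|o_I-y\|\le\delta\sigma_I\le2\sigma_J$, so $o_I$ also leads the smaller ball $B(y,2\sigma_J)$. ∎

**Axes.** The axis $\gamma_I$ of an atom is its location, and the axis of a quiet piece is the constant $o_I$. In both cases this point is also the *anchor* of the piece.

For a loud merged piece, choose typical times $t\le1/3$ and $t'\ge2/3$. Let $z,z'$ be the leaders of the balls of radius $\delta\sigma_I/2$ around $y_I(t),y_I(t')$. Round $t$ down and $t'$ up to multiples of $\delta$. Let $\gamma_I$ be the affine map with values $z,z'$ at the rounded times, and let the anchor be $z$. Note that $\|\gamma_I(1)-\gamma_I(0)\|\le3(1+\delta)\sigma_I\le4\sigma_I$.

For either kind of merged piece, the affine map $\gamma_I-\chi_I$ has norm at most $S_I+1.5\delta\sigma_I$ somewhere in $[0,1/3]$ and somewhere in $[2/3,1]$. Its norm on $[0,1]$ is then at most three times this bound. Hence every piece satisfies
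$$\|\gamma_I-y_I\|_\infty\le5Y_I. \tag{7}$$

**Radii and durations.** The *grain* $g_I$ is the power of two in $(\delta\sigma_I/2,\delta\sigma_I]$. Let $R_I$ be $2000Y_I$ rounded up to a multiple of $g_I$, so
$$2000Y_I\le R_I\le2001Y_I. \tag{8}$$
For a merged piece and a large absolute constant $A$, put
$$b_I=\big\lceil A(\ln\lambda+\bar G_{I_1}+\bar G_{I_2})\big\rceil,\qquad \mathrm{pay}_I=\eta b_I\sigma_I+\varepsilon R_I+\delta\sigma_I . \tag{9}$$
Call $I$ *free* if $I,I_1,I_2$ are all quiet, and *paid* otherwise. Define
$$D_I=\begin{cases}\sigma_I&\text{if $I$ is free},\\ \sigma_I+33\,\mathrm{pay}_I&\text{if $I$ is paid}.\end{cases} \tag{10}$$
Since $b_I=O(\lambda)$ and $R_I=O(\sigma_I)$, we have $D_I\le2\sigma_I$ for large $n$, as promised.

### 4.2 Bounding the Payments

**Lemma 4.3 (Flatness).** $\sum_IS_I^q/\sigma_I^{q-1}=O(N)$.

*Proof.* Let $v_I=(\chi_I(1)-\chi_I(0))/D_I$, a vector in the unit ball, and let $\mathcal E_I=D_I\varphi(v_I)$. For a merged piece,
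$$v_I=\frac{\sigma_I}{D_I}\big(\beta_Iv_{I_1}+(1-\beta_I)v_{I_2}\big),\qquad h_I=\beta_I(1-\beta_I)\sigma_I\|v_{I_1}-v_{I_2}\|.$$
As $\varphi$ is convex and $\varphi(0)=0$, we have $\mathcal E_I\le\sigma_I\varphi(\beta_Iv_{I_1}+(1-\beta_I)v_{I_2})$. Lemma 2.2 and Claim 4.1 now give
$$\mathcal E_{I_1}+\mathcal E_{I_2}-\mathcal E_I\ge\tfrac2{11}\,h_I^q/\sigma_I^{q-1}.$$
The left sides telescope to at most $KN$. Including the atoms, $\sum_Ih_I^q/\sigma_I^{q-1}=O(N)$.

Let $J$ be the child of $I$ with larger $S_J$. Then $S_I$ is a convex combination of $52h_I$ and $1.04S_J$. Since $1.04^q/1.1^{q-1}<0.99$ for $q\ge2$,
$$\frac{S_I^q}{\sigma_I^{q-1}}\le52^q\frac{h_I^q}{\sigma_I^{q-1}}+0.99\,\frac{S_J^q}{\sigma_J^{q-1}}.$$
Sum over all pieces and rearrange. ∎

The next lemma plays the role of the ball-growth argument in [CJLW22].

**Lemma 4.4 (Growth).** $\sum_I\sigma_I\bar G_I=O(\Lambda D_F)$ *and* $\sum_{I\text{ paid}}\sigma_I=O(\Lambda D_F)$.

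*Proof.* By induction from $F$ downward, a piece $I$ occupies an interval of length at least $D_I/D_F$ in the domain of $y_F$. On that interval, $y_F$ is an affine reparametrization of $y_I$.

Fix a time in this domain, and let $y$ be the position at that time. The scales of the pieces containing it increase by factors of at least $1.1$. So each radius lies in $O(\ln\lambda)$ of their ranges $[\delta\sigma_I/2,200\sigma_I]$.

By Lemma 2.1, the nondecreasing function $\rho\mapsto\ln(1/\omega(y,\rho))$ has $O(\lambda)$ jumps, of total height $O(\lambda)$. The value of $G_I$ at our time is its increase over the range of $I$, so these values sum to $O(\Lambda)$. If the time is unsettled in $I$, then the range of $I$ contains a jump. This happens for $O(\Lambda)$ pieces.

Now integrate over time. Atoms contribute at most $\lambda N\le\lambda D_F$, and a loud merged piece is unsettled for more than $0.01$ of its time. We obtain the first bound, as well as $\sum_{I\text{ loud}}\sigma_I=O(\Lambda D_F)$. A paid piece is loud or has a loud child, so Claim 4.1 gives the second bound. ∎

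**Lemma 4.5.** $D_F\le2N$.

*Proof.* Lemma 4.4 and Claim 4.1 give $\sum_{\text{paid}}b_I\sigma_I=O(\Lambda\ln\lambda)D_F$. By Hölder's inequality and Lemmas 4.3 and 4.4,
$$\sum_{\text{paid}}S_I\le\Big(\sum_I\frac{S_I^q}{\sigma_I^{q-1}}\Big)^{1/q}\Big(\sum_{\text{paid}}\sigma_I\Big)^{1-1/q}=O(\Lambda^{1-1/q})D_F .$$
Therefore
$$D_F=N+33\sum_{\text{paid}}\mathrm{pay}_I\le N+O\big(\eta\Lambda\ln\lambda+\varepsilon\Lambda^{1-1/q}+\delta\Lambda\big)D_F .$$
For small $c_0$ and large $n$, the last term is at most $D_F/2$. ∎

### 4.3 The Tree of One Word

Since $\delta\sigma_F\ge\Delta$, the piece $F$ is quiet and $o_F$ is the leader of $X$. The *nodes* are $F$, the loud pieces, and the quiet children of loud pieces.

A real atom receives its leaf tube. Any other node $I\ne F$ receives the tube $(\gamma_I,\hat D_I,R_I)$, where $\hat D_I$ is $D_I$ rounded up to a multiple of $g_I$. The root $F$ receives the axis $o_F$. Its duration and radius are $O(Z)$ upper bounds on $D_F$ and $R_F$ that hold for all admissible words. These exist by Lemma 4.5, (6) and (8).

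Let $J\ne F$ be a node, and let $I$ be the piece into which it was merged. We attach $J$ by an edge $e$ with $r_e=R_I$ and $b_e=b_I$, and reserve an interval for it as follows.

- If $I$ is loud, attach $J$ to $I$. Split $[0,\hat D_I]$ between the two children in the ratio $D_{I_1}:D_{I_2}$.
- If $I$ is quiet, then $J$ is loud. Attach $J$ to the highest piece reachable from $I$ through quiet ancestors. The nodes attached to that piece receive consecutive intervals, from left to right, of lengths $D_J+3\,\mathrm{pay}_I$. They fit within its duration by (10).

In both cases the reserved length is between $D_J+3\,\mathrm{pay}_I$ and $3\sigma_I$. Obtain $W_e$ by rounding the endpoints inward to multiples of $g_I$. Then
$$w_e\ge D_J+3\,\mathrm{pay}_I-2\delta\sigma_I\ge(D_J+\delta\sigma_I)+\eta b_ew_e+\varepsilon r_e,$$
which proves (T1).

For (T2), let $s'$ be the time of $I$ corresponding to time $s$ of $J$. If $I$ is loud, rounding shifts the argument of its axis from $s'$ by at most $\delta$. If $I$ is quiet, the node above $J$ has the same constant axis as $I$, by Claim 4.2. In either case, (6), (7) and (8) bound the left side of (T2) by
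$$4\delta\sigma_I+5Y_I+5Y_J+R_J\le\Big(9+\frac{2006}{1.02}\Big)Y_I\le0.99R_I .$$
Radii increase along ancestors, so $r_e$ is at most the radius of the node above $J$, with equality when that node is loud.

Finally, delete all nodes that contain no real atom. The remaining tree satisfies (T1) and (T2), and it spells our word.

### 4.4 Combining the Trees

The *label* of a node consists of its tube, its anchor, and its kind: leaf, loud merged piece, or quiet piece. The *description* of an edge consists of $W_e,r_e,b_e$ and the label of the child. All admissible words give the same root label.

For each label, collect all distinct edge descriptions that occur directly below it, over all admissible words. Unfold these into a tree, starting from the root label. This tree is finite, since there are finitely many admissible words and durations strictly decrease along edges. It satisfies (T1) and (T2) and contains the tree of each word. The next lemma therefore completes the proof of Lemma 3.1.

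**Lemma 4.6.** *The combined tree satisfies (T3).*

*Proof.* Fix a node $u$ with anchor $o$, and fix $\theta$ and $b$. Consider an edge leaving $u$ with $b_e=b$ and $\theta\in W_e$. It arises, for some word, from a child $J$ of a piece $I$. Then $\bar G_J\le b/A$ and $\ln\lambda\le b/A$, and $o$ is within $2\sigma_I$ of every value of $y_I$.

Let $\mathcal L=\mathcal L(o,\exp(100b/A))$. By Lemma 2.1, $|\mathcal L|\le\exp(O(b/A))$.

Suppose $J$ is merged, $s$ is typical in $J$, and $y=y_J(s)$. We claim that for $\delta\sigma_J/2\le\rho\le2\sigma_J$, the leader $z$ of $B(y,\rho)$ lies in $\mathcal L$. Indeed, $\|z-o\|\le4\sigma_I$, so $B(o,\|z-o\|)\subseteq B(y,6\sigma_I)\subseteq B(y,200\sigma_J)$. Thus
$$U(z)\le\omega(y,\delta\sigma_J/2)\le\exp(100\bar G_J)\,\omega(y,200\sigma_J)\le\exp(100b/A)\,\omega(o,\|z-o\|).$$

We now count the possible descriptions.

*The axis and anchor of $J$.* If $J$ is loud and merged, they are determined by two points of $\mathcal L$ and two multiples of $\delta$ in $[0,1]$. If $J$ is quiet, some time is both settled and typical, so $o_J\in\mathcal L$. If $J$ is a real atom, there are $n\le\exp(\bar G_J)\le\exp(b/A)$ choices.

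*The grain $g_I$.* If $u$ is loud, then $\sigma_I\in[D_u/3,D_u]$. If $J$ is a real atom, then $\sigma_I\in[1,11]$. Both cases leave $O(1)$ choices. Otherwise $J$ is loud and merged, so it has a time $s$ that is both typical and unsettled. The leaders of $B(y_J(s),\delta\sigma_J/2)$ and $B(y_J(s),2\sigma_J)$ lie in $\mathcal L$, and their distance is between $\delta\sigma_J/2$ and $3\sigma_J$. This leaves $O(|\mathcal L|^2\ln\lambda)$ choices.

*The remaining numbers.* Given $g_I$, there are $O(1)$ choices for $g_J$. Each of $\hat D_J,R_J,r_e,w_e$ is $O(\sigma_I)$ and is a multiple of one of these grains, except that a leaf's duration and radius are fixed. The endpoint $a_e$ is a multiple of $g_I$ within $3\sigma_I$ of $\theta$. Each number therefore has $O(1/\delta)$ choices.

In total there are $\exp(O(b/A))$ descriptions, with an absolute constant in the exponent. For large $A$, this is at most $2^b$. ∎

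## 5 Lower Bounds for MTS in Normed Spaces

A *velocity tree* of depth $0$ is a single vector, its root. A velocity tree of depth $i$, arity $m$ and root $v$ consists of:

- pairs $(w_1,a_1),\dots,(w_m,a_m)$ with $\frac1m\sum_jw_j=v$ and $\|a_j\|\ge1$;
- for each $j$, two velocity trees of depth $i-1$ and arity $m$, with roots $w_j\pm a_j$.

Its *top speed* is the largest norm of the root of a subtree. Its *mean speed* is the average norm of its leaves.

**Lemma 5.1.** *Let $L$ be large. Suppose $\mathcal X$ contains a velocity tree with root $0$, depth $L$, arity $m\le L^{O(1)}$, top speed at most $L^{0.9}$, and mean speed $V$. Then some set of $\exp(O(L\log L))$ points of $\mathcal X$ has competitive ratio $\Omega(L^2/(V+1))$.*

**Lemma 5.2.** *Let $\mathcal X$ be infinite-dimensional and superreflexive, and let $2<q<q(\mathcal X)$. For arbitrarily large $L$, there is a tree as in Lemma 5.1 with $V=O(L^{1/q}\log L)$.*

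We also use three classical facts.

- **Dvoretzky [Dvo61].** For every $L$, an infinite-dimensional Banach space contains vectors $e_1,\dots,e_L$ of norm at least $1$ with $\|\sum t_ie_i\|\le2\|t\|_2$ for all $t\in\mathbb R^L$.
- **James [Jam72].** If $\mathcal X$ is not superreflexive, then for some $\tau>0$ its unit ball contains arbitrarily long dyadic martingales whose steps all have norm at least $\tau$. In particular, $q(\mathcal X)=\infty$.
- **Pisier [Pis75].** If $\mathcal X$ is superreflexive, then $q(\mathcal X)<\infty$. Moreover, $\mathcal X$ has type $p$ for some $p\in(1,2]$. So the average of $m$ independent mean-zero vectors of norm at most $1$ has expected norm $O(m^{1/p-1})$.

**Proof of Theorems 3 and 4 assuming Lemmas 5.1 and 5.2.** A dyadic martingale whose steps have norm at least $1$ is a velocity tree of arity $1$. Signed sums of coordinate vectors give top speed $L^{1/p}$ in $\ell_p$, $p\ge2$. Signed sums of Dvoretzky's vectors give top speed at most $2\sqrt L$ in any infinite-dimensional space. Lemma 5.1 with $L=\Theta(\log n/\log\log n)$ proves Theorem 3, and also the lower bound in Theorem 4 when $q(\mathcal X)=2$.

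If $\mathcal X$ is not superreflexive, translating and scaling James's martingales gives top speed $O(1)$, and hence exponent at least $2$. In the remaining case $2<q(\mathcal X)<\infty$, apply Lemmas 5.2 and 5.1 and let $q$ increase to $q(\mathcal X)$. The upper bound in Theorem 4 follows from Theorem 1, or from [BCLL19] when $q(\mathcal X)=\infty$. ∎

### 5.1 Proof of Lemma 5.1

Put $M=\lceil L^{0.9}\rceil$ and $T_0=\Phi_0=1$, and define
$$r_i=\max\Big\{24M,\Big\lceil\sqrt{2\Phi_{i-1}/T_{i-1}}\Big\rceil\Big\},\qquad T_i=4mr_i^2\,T_{i-1},\qquad \Phi_i=m\big(4r_i^2+r_i/8\big)\Phi_{i-1}.$$
The ratio $\Phi_i/T_i$ grows by the factor $1+1/(32r_i)$ at level $i$. After $O(M\log M)=o(L)$ levels, the second term of the maximum takes over. From then on, $\sqrt{\Phi_i/T_i}$ increases by $\Theta(1)$ per level. Hence $\Phi_L/T_L=\Theta(L^2)$, and $r_i=O(L)$ for all $i\le L$.

**The games.** The level-$i$ game is a random finite sequence of sets of tokens, starting and ending with a single token. Its distribution does not depend on the velocities. Each depth-$i$ subtree, with root $v$, *realizes* the game by placing the tokens in $\mathcal X$. The first token is at $0$, the last is at $T_iv$, and all are within $MT_i$ of $0$.

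At level $0$, there are three successive single tokens, placed at $0$, at a fixed unit vector, and at $v$.

At level $i$, write $r=r_i$ and $T=T_{i-1}$. The game consists of $m$ consecutive *duels*, one for each pair $(w,a)$ at the root. A duel has two runners, $+$ and $-$, starting at the same point. Each has a route of $4r^2$ consecutive legs, which are translated realizations of level-$(i-1)$ games. Runner $\pm$ uses the subtree with root $w\pm a$ for its first $2r^2$ legs, and the subtree with root $w\mp a$ for the rest. Both routes have displacement $4r^2Tw$, so the stated properties of realizations follow by induction.

A duel is played in rounds, each using a fresh level-$(i-1)$ game.

1. **Split.** For $r^2$ rounds, both runners play the same game simultaneously on their next legs. Each has its own copy of the tokens.
2. **Race.** In each round a fair coin selects a runner to play its next leg, while the other keeps one stationary token. The race stops after $r^2$ rounds, or when one runner leads by $r$ legs.
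3. **Finish.** The leading runner is dropped, with runner $+$ dropped in a tie. The other plays its remaining legs.

Suppose the runners have completed $j_+,j_-\le2r^2$ legs when a round begins. Throughout that round, tokens of different runners are at distance at least
$$\big(j_++j_--M|j_+-j_-|-2M\big)\,T, \tag{11}$$
even if they belong to different steps of the round.

A *player* picks a token at each step, knowing the game so far. Its *charge* for a step is the smaller of $T_i$ and the least distance between its two tokens over all realizations. It may also quit at any step, paying $2\Phi_i$ and nothing further.

**Claim 5.3.** *Every player pays at least $\Phi_i$ in expectation in the level-$i$ game.*

*Proof.* At level $0$, the first step is charged $1$. For level $i$, we assign a value to each round. The first $2M$ split rounds and the first finish round of a duel have value $0$. Race rounds have value $\Phi_{i-1}/2$. All other rounds have value $\Phi_{i-1}$.

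For now, charge only $2\Phi_{i-1}$ for quitting. We show that, conditioned on the past, a player who has not yet quit pays at least the value of the round in expectation.

- In finish rounds after the first, this is the inductive hypothesis.
- In split rounds after the first $2M$, the bound (11) is at least $T$. Forgetting which runner a token belongs to thus yields a level-$(i-1)$ player whose charges are no larger.
- In race rounds, (11) is at least $r^2T\ge2\Phi_{i-1}$. With probability $1/2$ the player's runner is selected, and then changing runners costs at least as much as quitting the smaller game.

The values of all rounds sum to at most $m(4r^2+r/2)\Phi_{i-1}\le2\Phi_i-2\Phi_{i-1}$. So the rest of the true quitting price covers all rounds that a player skips. The player's expected payment is therefore at least the expected total value.

Suppose a race lasts $t$ rounds and ends with lead $\Gamma\le r$. The trailing runner has $3r^2-(t-\Gamma)/2$ legs left, so the duel has value
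$$\big(4r^2+\Gamma/2-2M-1\big)\Phi_{i-1}.$$
Optional stopping gives $\mathbb E\Gamma^2=\mathbb Et\ge r^2\Pr[\Gamma<r]$. Also $\mathbb E\Gamma^2\ge r^2\Pr[\Gamma=r]$. Hence $\mathbb E\Gamma\ge\mathbb E\Gamma^2/r\ge r/2$. Since $2M+1\le r/8$, the expected value of the $m$ duels is at least $\Phi_i$. ∎

Now realize the level-$L$ game using the given tree. The starting point of each leg is deterministic. So the set $X$ of possible positions has at most $3\prod_i8mr_i^2=\exp(O(L\log L))$ points.

At each step, issue the task that is zero at the current tokens and infinite elsewhere. An online algorithm defines a player and moves at least as far as that player is charged. Its expected cost is thus at least $\Phi_L$.

The offline solution follows the surviving runner in every duel, recursively. It traverses $T_L$ level-$0$ games and uses every leaf of the velocity tree equally often. It therefore pays at most $T_L(2+V)$. The game ends at its starting point $0$, so independent repetitions eliminate any additive constant. The ratio is at least $\Phi_L/(T_L(2+V))=\Omega(L^2/(V+1))$. ∎

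### 5.2 Proof of Lemma 5.2

Let $N(\tau)$ be the supremum, over dyadic martingales in the unit ball, of the expected number of steps of norm at least $\tau$. It is finite because $q(\mathcal X)<\infty$.

There are arbitrarily small $\tau$ with $N(\tau)\ge\tau^{-q}$. Otherwise, grouping steps by dyadic ranges of their norms would give martingale cotype $q'$ for every $q'>q$. Fix such a $\tau$, and put $L=\lfloor\tau^{-q}/4\rfloor$.

Take a martingale for which the expected number of such steps is at least $\frac34N(\tau)$. That expectation is at most $L+N(\tau)\Pr[\text{at least $L$ such steps}]$. So this probability is at least $1/2$.

Starting from $0$, concatenate the increments of $k=\lceil\log_2L\rceil$ independent copies, scaled by $1/\tau$. Then append the steps $\pm e_1,\dots,\pm e_L$ from Dvoretzky's theorem. Call a step *long* if its norm is at least $1$, and stop after the $L$-th long step.

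The resulting martingale always has norm at most $2k/\tau+2\sqrt L=O(\sqrt L\log L)$. It reaches the appended steps with probability at most $1/L$. Its expected final norm is thus $O(L^{1/q}\log L)$.

It remains to compress the short steps, which we do by Maurey's sampling argument. Consider the initial state, or a state just after a long step other than the last, with value $v$. The norm of each step is known before its sign is drawn, so the moment just before the next long step is a stopping time. Hence the value $w$ at that moment has conditional mean $v$. The next value is $w\pm a$ with $\|a\|\ge1$.

Draw $m$ independent continuations up to that moment. By Pisier's type bound, for a suitable $m=L^{O(1)}$ some outcome has both of the following properties:

- The average of the sampled values $w$ is within $1/L$ of $v$.
- The conditional expected final norm, averaged over the samples, exceeds its value at the current state by at most $1/L$.

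Fix such an outcome, keep both signs of each of its $m$ long steps, and recurse.

Finally, from the top down, translate everything below each state so that the average of its sampled values is exact. Each vector moves by at most $1$ in total. The result is a velocity tree of depth $L$ and root $0$, with top speed $O(\sqrt L\log L)\le L^{0.9}$ and mean speed $O(L^{1/q}\log L)$. ∎
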